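\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\tC}{\widetilde{C}}
\DeclareMathOperator{\cg}{cov.gon}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\mfd}{mfd}
\DeclareMathOperator{\cfd}{cfd}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\theoremstyle{definition}
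\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{setup}[thm]{Set-up}
\numberwithin{equation}{section}

\begin{document}

\title{A Lefschetz theorem for rational maps from complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We prove that a rational map of low degree from a smooth complete intersection onto a uniruled variety extends to the ambient variety. As a result, the measures of irrationality of the complete intersection are determined asymptotically by the geometry of the ambient variety.

Two such measures will concern us. For a projective variety $X$ of dimension $n$, the \textit{degree of irrationality} and the \textit{covering gonality} are
\begin{align*}
\irr(X)&=\min\{\deg\varphi \mid \varphi\colon X\dashrightarrow\P^n \text{ is dominant}\},\\
\cg(X)&=\min\{k \mid \text{a general point of $X$ lies on a curve of gonality } k\}.
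\end{align*}
The model for their study is Noether's theorem on a smooth plane curve of degree $d$. It has a numerical half, that the gonality is $d-1$, and a structural half, that the gonal maps are projections. Both halves were carried over to very general hypersurfaces of large degree in \cite{BCD14,BDELU17}. For complete intersection curves the numerical half is Lazarsfeld's bound \cite[Exercise 4.12]{Laz97}, and the structural half was proved under mild conditions on the degrees by Hotchkiss, Lau and Ullery \cite{HLU20}.

For complete intersections of type $(d_1,\dots,d_r)$ and higher dimension, \cite[Problem 4.1]{BDELU17} asks for lower bounds that are multiplicative in the $d_i$. Chen \cite{Chen21} found such bounds for very general complete intersections of dimension two or codimension two. Chen, Church and Zhao \cite{CCZ24} then showed that $\cg(X)\geq(1-\epsilon)d_1\cdots d_r$ for a general complete intersection of large multidegree in projective space. These results do not describe the maps of low degree.

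The closest structural result is due to Levinson, Stapleton and Ullery \cite{LSU23}, following \cite{SU20}. They consider a smooth \emph{divisor} $X$ of large degree in a smooth variety $Y$, and show that the maps computing $\irr(X)$ extend to fibrations of $Y$ in curves. (For regular maps there are older extension theorems of Sommese \cite{Som76}, Serrano \cite{Ser87} and Paoletti \cite{Pao95}.) By iteration they reach general complete intersections with $d_1\ll d_2\ll\dots\ll d_r$. Their argument rests on Banerjee's theorem that small Cayley--Bacharach sets lie on curves of low degree. When $r\geq2$ and the degrees are comparable, the fibers have to be placed on varieties of dimension $r$ instead.

Our main result does this for every smooth complete intersection in every ambient variety. It also covers maps whose degree is far above the minimum. We order the degrees so that $d_1\leq\dots\leq d_r$. The \textit{fiber degree} of a dominant rational map from $Y\subset\P^M$ is the degree of the closure of a general fiber, which may be reducible.

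\begin{Lthm}\label{thm:A}
For each $M$ there is a constant $c>0$ with the following property. Let $Y\subset\P^M$ be a projective variety, and let $X\subset Y$ be a smooth complete intersection of type $(d_1,\dots,d_r)$ and dimension $n\geq1$, with $d_1\geq(\deg Y)/c$. Let $\varphi\colon X\dashrightarrow B$ be a dominant rational map to a uniruled variety of dimension $n$ such that
\[ \deg\varphi\leq c\,d_1\cdot(d_1\cdots d_r). \]
Then $\varphi$ is the restriction of a unique rational map $\Phi\colon Y\dashrightarrow B$ of fiber degree $\delta\leq 4\deg\varphi/(d_1\cdots d_r)$, and
\[ \delta\prod_{i=1}^r(d_i-2n\delta)\ \leq\ \deg\varphi\ \leq\ \delta\prod_{i=1}^r d_i. \]
\end{Lthm}

\noindent The range of degrees is optimal up to the value of $c$; see Remark~\ref{rem:sharp}. We prove the theorem more generally for correspondences, and for subvarieties that are only close to being complete intersections, such as zero loci of sections of highly twisted vector bundles.

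Now let $\dim Y=n+r$. As in \cite{LSU23}, write $\mfd_r(Y)$ for the least fiber degree of a dominant map $Y\dashrightarrow\P^n$. Write $\cfd_r(Y)$ for the least degree of a general fiber of $\W\to B$, where $B$ is a uniruled $n$-fold and $\W\subset Y\times B$ is a subvariety of dimension $n+r$ dominating both factors. For $r=0$ these numbers are $\irr(Y)$ and $\cg(Y)$.

\begin{Lthm}\label{thm:B}
Let $Y\subset\P^M$ be a projective variety of dimension $n+r$, with $n,r\geq1$. Put $\alpha=\mfd_r(Y)$ and $\beta=\cfd_r(Y)$. There is a number $d_0=d_0(Y)$ such that every smooth complete intersection $X\subset Y$ of type $(d_1,\dots,d_r)$ with $d_1\geq d_0$ satisfies
\[ \alpha\prod_{i=1}^r(d_i-2n\alpha)\leq\irr(X)\leq\alpha\prod_{i=1}^r d_i,\qquad
\beta\prod_{i=1}^r(d_i-2n\beta)\leq\cg(X)\leq\beta\prod_{i=1}^r d_i. \]
Every map computing $\irr(X)$ is the restriction of a map computing $\mfd_r(Y)$.
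\end{Lthm}

When $Y=\P^{n+r}$ we have $\alpha=\beta=1$, but Theorem~\ref{thm:A} says a good deal more than the resulting multiplicative bound. For $d_1$ large, every dominant map $X\dashrightarrow\P^n$ of degree less than $2\prod(d_i-4n)$ is cut out by a family of $r$-planes, exactly one of which passes through a general point of $\P^{n+r}$. Up to $c\,d_1\deg X$, the degrees of all dominant maps lie in intervals ending at the multiples $\delta\cdot\deg X$. These intervals are separated by gaps until $\delta$ is of order $\sqrt{d_1}$, as Greco and Raciti \cite{GR91} showed for plane curves. Finally, a uniruled variety dominated by $X$ with degree in this range must be unirational.

In \S1 we reduce both theorems to a statement about curves in $X\times\P^1$ (Theorem~\ref{thm:curves}) and a statement about correspondences (Theorem~\ref{thm:corr}). In \S2 we estimate the slopes of the normal bundles of such curves. The two statements are proved in \S3 and \S4. The ground field is $\C$, and varieties are irreducible.

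\section{Reduction step}

We work in the following generality.

\begin{setup}\label{setup}
Let $Y\subset\P^M$ be a projective variety of dimension $n+r$, where $n,r\geq1$. Let $X\subset Y$ be a smooth projective subvariety of dimension $n$ contained in the smooth locus of $Y$. Assume that there are sections $F_i\in H^0(Y,\O(d_i))$ vanishing on $X$, with $1\leq d_1\leq\dots\leq d_r$, and a section $\Delta\in H^0(Y,\O(e))$ not vanishing identically on $X$, such that
\[ \Delta\cdot\I_X\subset(F_1,\dots,F_r)\qquad\text{and}\qquad e\leq d_1/2. \]
Complete intersections are the case $e=0$, $\Delta=1$. We write $H$ for the hyperplane class of $\P^M$, and put
\[ \Pi=d_1\cdots d_r,\qquad \gamma=3(2M)^r. \]
\end{setup}

The map $\bigoplus\O_X(-d_i)\to N^\vee_{X/Y}$ given by the $F_i$ has cokernel killed by $\Delta$. We therefore get generically bijective maps
\begin{equation}\label{eq:normal}
N_{X/Y}^\vee\hookrightarrow\bigoplus_{i=1}^r\O_X(e-d_i),\qquad \bigoplus_{i=1}^r\O_X(d_i-e)\hookrightarrow N_{X/Y}.
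\end{equation}

Let $u\colon\tC\to Z$ be a nonconstant map from a smooth projective curve to a smooth variety. Its \textit{normal bundle} $N_{u/Z}$ will mean the quotient of $u^*T_Z$ by the saturation of $T_{\tC}$. This is compatible with finite covers of $\tC$. The curves on $X$ form countably many families. By generic smoothness, a curve through a very general point of $X$ has generically globally generated normal bundle. So we can fix a set $X^\circ\subset X\cap\{\Delta\neq0\}$, the complement in $X$ of countably many proper closed subsets, such that $N_{u/X}$ is nef whenever the image of $u$ meets $X^\circ$.

Call an irreducible curve $C\subset X\times\P^1$ a \textit{moving curve of degree $k$} if it has degree $k\geq1$ over $\P^1$ and its image in $X$ is a curve meeting $X^\circ$.

\begin{thm}\label{thm:curves}
There is a constant $c_1=c_1(M)>0$ with the following property. In Set-up~\ref{setup}, suppose that $e,\deg Y\leq c_1d_1$, and let $C$ be a moving curve of degree $k\leq c_1d_1\Pi$. Then $C$ lies on a variety $V\subset Y\times\P^1$ of dimension $r+1$ such that:
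\begin{enumerate}[\upshape(i)]
\item a general fiber of $V\to\P^1$ has degree at most $4k/\Pi$;
\item $2(H\cdot C)>\Pi\cdot(H^{r+1}\cdot V)$;
\item at a general point of $C$, the variety $V$ is smooth and transverse to $X\times\P^1$ in $Y\times\P^1$.
\end{enumerate}
\end{thm}

By a \textit{correspondence of degree $k$} we mean an $n$-dimensional subvariety $X'\subset X\times B$ that dominates both factors and has degree $k$ over $B$, where $B$ is a uniruled projective $n$-fold. The least degree of a correspondence is $\cg(X)$. Indeed, the preimages in $X'$ of rational curves covering $B$ give curves of gonality at most $k$ covering $X$. Conversely, a covering family of $k$-gonal curves can be taken to have a base $T$ of dimension $n-1$. After a base change it has a rational map of degree $k$ to $B=T\times\P^1$, and we take its image in $X\times B$.

\begin{thm}\label{thm:corr}
There is a constant $c=c(M)\in(0,1/100]$ with the following property. In Set-up~\ref{setup}, suppose that $e,\deg Y\leq c\,d_1$, and let $X'\subset X\times B$ be a correspondence of degree $k\leq c\,d_1\Pi$. Then $X'$ lies on a unique variety $\W\subset Y\times B$ of dimension $n+r$ whose general fiber over $B$ has degree $\delta\leq d_1/5$. Moreover:
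\begin{enumerate}[\upshape(i)]
\item over a general point of $X$, the fiber of $p\colon\W\to Y$ equals the fiber of $X'\to X$, and $p$ is \'etale at every point of it;
\item $\delta\leq4k/\Pi$, and $\ \delta\prod_{i}(d_i-2n\delta-e)\leq k\leq\delta\,\Pi$.
\end{enumerate}
\end{thm}

\noindent We first deduce the results of the introduction from this theorem.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Since $X$ is a smooth complete intersection, $Y$ is smooth along $X$. We may assume that $B$ is projective, and we apply Theorem~\ref{thm:corr} to the graph $X'$ of $\varphi$. Over a general point $x\in X$, the proper map $p$ has a single point, at which it is \'etale. Thus $p$ is an isomorphism over a neighborhood of $x$. Hence $\W$ is the graph of a rational map $\Phi\colon Y\dashrightarrow B$ that is defined at $x$ and restricts to $\varphi$. The inequalities are (ii). Uniqueness follows from that of $\W$, since $4k/\Pi\leq d_1/5$.
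\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We begin with the upper bounds. Fix $\W\subset Y\times B$ computing $\cfd_r(Y)$, or let $\W$ be the graph of a map computing $\mfd_r(Y)$. Let $\delta_0\in\{\alpha,\beta\}$ be its fiber degree. After resolving the rational map from $B$ to the Chow variety of $Y$, we may assume that every fiber of $\W\to B$ lies in a closed subset of $Y$ of pure dimension $r$ and degree at most $\delta_0$.

Choose a nonzero section $G\in H^0(Y,\O(m))$ such that $p\colon\W\to Y$ is finite and \'etale over $\{G\neq0\}$. If $G$ vanishes along $X$ to order $j\geq1$, it gives a nonzero section of $(\Sym^jN^\vee_{X/Y})(m)$, and \eqref{eq:normal} forces $m\geq d_1$. So for $d_1>m$ the set $p^{-1}(X)$ has an $n$-dimensional component $X'$ dominating $X$, and $X'$ is birational to $X$ if $p$ is birational. If also $d_1>\gamma\delta_0$, then Corollary~\ref{cor:isolated} below shows that $X'\to B$ is generically finite, of degree at most $\delta_0\Pi$. This gives both upper bounds.

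Now take a correspondence, respectively a map to $\P^n$, of least degree $k$. Then $k\leq\delta_0\Pi$, so Theorem~\ref{thm:corr}, respectively Theorem~\ref{thm:A}, applies once $d_1$ is large. It produces a family on $Y$ whose fiber degree $\delta$ satisfies $\delta_0\leq\delta\leq4\delta_0$ and
\[ \delta\prod_i(d_i-2n\delta)\leq k\leq\delta_0\Pi. \]
For $d_1$ large in terms of $n$, $r$ and $\delta_0$, this forces $\delta=\delta_0$.
\end{proof}

\begin{example}
Let $Y$ be smooth, fix a vector bundle $E$ of rank $r$, and let $X$ be a smooth $n$-fold which is the zero scheme of a section $s$ of $E(d)$. Choose $m\geq0$ such that $E^\vee(m)$ and $(\det E)(m)$ are globally generated. A general map $\psi\colon E\to\O(m)^{\oplus r}$ turns $s$ into $r$ sections $F_i$ of degree $d+m$. Take for $\Delta$ the product of $\det\psi$ and a general section of $(\det E)(m)$. For large $d$ this puts us in Set-up~\ref{setup} with $e=(r+1)m$, independently of $d$. The same works summand by summand for $\bigoplus E_j(d_j)$. In particular it works for intersections of divisors in linear systems $|m_iA+D_i|$, with $A$ ample and the $D_i$ fixed. The two proofs above then apply with $d_i-2n\delta$ replaced by $d_i-2n\delta-e$.
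\end{example}

\begin{remark}\label{rem:sharp}
Let $Y=\P^{n+r}$. Take general linear forms $l_0,\dots,l_{n-1}$ and general forms $P,Q$ of degree $\delta$. The map $(l_1/l_0,\dots,l_{n-1}/l_0,P/Q)$ has fiber degree $\delta$ on $Y$ and degree $\delta\Pi$ on $X$, so the upper bound in Theorem~\ref{thm:A} is attained. When $\delta=d_1$, replacing $P$ by $P+F_1$ changes the map on $Y$ but not on $X$. Thus uniqueness fails at degree $d_1\Pi$.

Some hypothesis on $B$ is needed, as the identity map of $X$ shows. None is needed for extending a dominant map $\varphi\colon X\dashrightarrow Z$ with $\dim Z<n$ and fiber degree $k\leq c\,d_1\Pi$. In that case a general linear projection gives a map $X\dashrightarrow Z\times\P^{n-\dim Z}$ of degree $k$ with uniruled target, to which Theorem~\ref{thm:A} applies.
\end{remark}

Here is the plan of the remaining proofs, which make no use of holomorphic forms or of the Cayley--Bacharach condition. The normal bundle of a moving curve in $\P^M\times\P^1$ has $r$ large Harder--Narasimhan slopes, inherited from $N_{X/Y}$. Counting sections on the formal neighborhood of the curve shows that the product of all the slopes is less than $3k$. So the other slopes are small, and there is a destabilizing subbundle of rank $r$. We show that this subbundle is tangent to an algebraic variety $V$ of low degree. Such counts go back to Hartshorne \cite{Har68}. They were used by Napier and Ramachandran \cite{NR98} for weak Lefschetz theorems, and by Bost \cite{Bos01} and Bogomolov--McQuillan \cite{BM16} for the algebraicity of leaves. Here no leaf is given in advance, and we need sharp control of degrees. The passage from Theorem~\ref{thm:curves} to Theorem~\ref{thm:corr} follows \cite{BDELU17,LSU23} in examining the residual components of $p^{-1}(X)$.

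\section{Numerical invariants of moving curves}

The \textit{slopes} of a vector bundle on a smooth projective curve are the slopes of its Harder--Narasimhan quotients, each repeated according to its rank.

\begin{lemma}\label{lem:count}
Let $\E$ be a vector bundle on a smooth projective curve, with slopes $\mu_1,\dots,\mu_s>0$. For every line bundle $A$ of degree at most $\lambda$,
\[ \sum_{j\geq0}h^0(\Sym^j\E^\vee\otimes A)\leq\frac{\lambda^{s+1}}{(s+1)!\,\mu_1\cdots\mu_s}+O(\lambda^s)\qquad(\lambda\to\infty), \]
where the implied constant depends only on $\E$.
\end{lemma}

\begin{proof}
A semistable bundle of slope $\mu<0$ has no sections. If $\mu\geq0$, twisting down by $\lfloor\mu\rfloor+1$ points shows that $h^0$ is at most $\mu+1$ times the rank. In characteristic zero, tensor products and symmetric powers preserve semistability \cite[\S6.4]{Laz04}. So the slopes of $\Sym^j\E^\vee\otimes A$ are the numbers $\deg A-\sum a_i\mu_i$, where $a_i\geq0$ are integers with sum $j$. Our sum is therefore at most the sum of $\lambda+1-\sum a_i\mu_i$ over the lattice points of the simplex $\{a_i\geq0,\ \sum a_i\mu_i\leq\lambda\}$. Comparison with the integral gives the result.
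\end{proof}

For the rest of the section we are in Set-up~\ref{setup}. Let $C$ be a moving curve of degree $k$, let
\[ u=(u_1,\pi)\colon\tC\longrightarrow\P^M\times\P^1 \]
be its normalization, and put $D=H\cdot C>0$. The bundle $\N=N_{u/\P^M\times\P^1}$ has rank $M$. We write its slopes as
\[ D\nu_1\geq\dots\geq D\nu_M. \]

Suppose that a section of a line bundle $L$ on $\P^M\times\P^1$ vanishes to order exactly $j$ at a general point of $C$. It then vanishes to order at least $j$ at every point of $C$, so its $j$-jet is a nonzero section of $u^*(\Sym^j\Omega\otimes L)$. This section lies in the subbundle $\Sym^j\N^\vee\otimes u^*L$ generically, hence everywhere. We call it the \textit{leading term}.

\begin{proposition}\label{prop:slopes}
The slopes of a moving curve of degree $k$ satisfy:
\begin{enumerate}[\upshape(a)]
\item $\nu_M\geq1$ and $\nu_1\cdots\nu_M<3k$;
\item $\nu_{r+1-i}+\nu_{r+2-i}+\dots+\nu_M\geq(d_1-e)+\dots+(d_i-e)$ for $1\leq i\leq r$;
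\item $\nu_r\geq d_1/(2M)$, $\ \nu_1\cdots\nu_r\geq3\Pi/\gamma$, and $\ 1\leq\nu_{r+1}<\gamma k/\Pi$.
\end{enumerate}
In particular $k>\Pi/\gamma$.
\end{proposition}

\begin{proof}
(a) As $\pi$ is nonconstant, the map $u_1^*T_{\P^M}\to\N$ is generically surjective. Since $T_{\P^M}(-1)$ is globally generated, $\nu_M\geq1$. Now take $L=\O(Mk,D)$, which has degree $(M+1)kD$ on $C$. Filter $H^0(L^m)$ by the order of vanishing along $C$. Leading terms embed the $j$-th graded piece in $H^0(\Sym^j\N^\vee\otimes u^*L^m)$. Letting $m\to\infty$ in Lemma~\ref{lem:count}, we get
\[ \frac{(Mk)^MD}{M!}\leq\frac{((M+1)kD)^{M+1}}{(M+1)!\,D^M\nu_1\cdots\nu_M}. \]
That is, $\nu_1\cdots\nu_M\leq(1+1/M)^Mk<3k$.

(b) There is a filtration $\N_1\subset\N_2\subset\N$ by subbundles with
\[ \N_1=N_{u/X\times\P^1},\qquad \N_2/\N_1=u_1^*N_{X/Y},\qquad \N/\N_2=u_1^*N_{Y/\P^M}. \]
The last piece is a quotient of $u_1^*T_{\P^M}$, so it is nef. The first is an extension of the nef bundle $N_{u_1/X}$ by a line bundle containing $\pi^*T_{\P^1}$, so it is also nef. By \eqref{eq:normal}, a quotient sheaf of rank $i$ of the middle piece has degree at least $D\sum_{l\leq i}(d_l-e)$.

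Define $\sigma(q)=0$ for $0\leq q\leq M-r$, and $\sigma(M-r+i)=\sum_{l\leq i}(d_l-e)$ for $1\leq i\leq r$. Giving a quotient of $\N$ of rank $q$ the induced filtration, we see that its degree is at least $D\sigma(q)$. Hence the sum of the $q$ smallest $\nu_j$ is at least $\sigma(q)$ whenever $q$ is the rank of a quotient of $\N$ by a step of its Harder--Narasimhan filtration. Between these values of $q$ the sum is linear, while $\sigma$ is convex. So the inequality holds for all $q$.

(c) By (b), $\nu_{r+1-i}\geq(d_i-e)/M\geq d_i/(2M)$. This gives the first two inequalities, and the third follows from (a).
\end{proof}

We will also use B\'ezout's inequality in the following form.

\begin{lemma}\label{lem:bezout}
In both statements, consider only components not contained in $\{\Delta=0\}$.
\begin{enumerate}[\upshape(a)]
\item Let $W\subset Y$ be closed of pure dimension $s\leq r$. The components of $X\cap W$ of dimension $s-j$ have total degree at most $d_rd_{r-1}\cdots d_{r-j+1}\cdot\deg W$.
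\item Let $V\subset Y\times\P^1$ be a variety of dimension $r+1$. Let $C_i$ be the one-dimensional components of $V\cap(X\times\P^1)$, and let $m_i$ be the multiplicity of the ideal $(F_1,\dots,F_r)$ in $\O_{V,C_i}$. Then $\sum m_i(H\cdot C_i)\leq\Pi\cdot(H^{r+1}\cdot V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Away from $\{\Delta=0\}$ the $F_i$ cut out $X$. For (a), intersect the components of $W$ with $F_r,F_{r-1},\dots,F_1$ in turn, leaving a variety unchanged if the next equation vanishes on it. Give a variety $Z$ of codimension $j$ in $W$ the weight $\deg Z/(d_r\cdots d_{r-j+1})$. Such a variety is only ever cut by equations of degree at most $d_{r-j}$, so the total weight never increases. For (b), intersect in the same way, keeping multiplicities and discarding any component on which the next equation vanishes. Since $H$ is nef, the step with $F_i$ multiplies the $H$-degree by at most $d_i$. Nothing containing one of the $C_i$ is discarded, because $F_1,\dots,F_r$ is a system of parameters in $\O_{V,C_i}$.
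\end{proof}

\begin{corollary}\label{cor:isolated}
Let $W\subset Y$ be closed of pure dimension $r$, with $\deg W<d_1/\gamma$. Then every point of $X^\circ\cap W$ is isolated in $X\cap W$, and there are at most $\Pi\cdot\deg W$ such points.
\end{corollary}

\begin{proof}
Suppose that $x\in X^\circ$ lies on a component of $X\cap W$ of positive dimension. By Lemma~\ref{lem:bezout}(a), that component has degree at most $(\Pi/d_1)\deg W<\Pi/\gamma$. Cutting with hyperplanes through $x$ gives an irreducible curve through $x$ of degree less than $\Pi/\gamma$. The graph of a general projection of this curve to $\P^1$ is a moving curve, which contradicts Proposition~\ref{prop:slopes}. The last assertion is again Lemma~\ref{lem:bezout}(a).
\end{proof}

\section{Proof of Theorem~\ref{thm:curves}}

Keep the notation of \S2, and let $h$ be the class of a point of $\P^1$. Put
\[ w=(r+1)2^{r+1}\gamma\,k/\Pi,\qquad \eta=e+M\gamma\,k/\Pi+2Mw. \]
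Both numbers are at most $c_1d_1$ times a constant depending only on $M$. So we can choose $c_1=c_1(M)$ small enough that the hypotheses of the theorem imply
\begin{equation}\label{eq:small}
\eta+\deg Y<\frac{d_1}{2M},\qquad \Big(1-\frac{\eta}{d_1}\Big)^r\geq\frac34,\qquad \frac{4k}{\Pi}<\frac{d_1}{\gamma}.
\end{equation}
By Proposition~\ref{prop:slopes}(c) we then have $\nu_r>\nu_{r+1}$. Thus the Harder--Narasimhan filtration of $\N$ contains a subbundle $\F$ of rank $r$, with slopes $D\nu_1,\dots,D\nu_r$.

Call a form of bidegree $(a,b)$ on $\P^M\times\P^1$ \textit{small} if $a\leq w$ and $b\leq wD/k$. The line bundle $u^*\O(a,b)$ then has degree at most $2wD$. If a small form vanishes on $C$, its differential is a map $\N\to u^*\O(a,b)$. This map kills $\F$, because $2w<\nu_r$.

The first task is to produce enough small forms. To pass from a form of high multiplicity to one of low degree we use a vanishing theorem, in the manner of Esnault and Viehweg \cite{EV83}; see also \cite[\S10.1]{Laz04}.

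\begin{lemma}\label{lem:forms}
There are small forms $G_1,\dots,G_{M-r}$ vanishing on $C$ whose differentials are independent at a general point of $C$.
\end{lemma}

\begin{proof}
Fix a point $z\in\tC$ at which $\pi$ is unramified. The fiber $\N^\vee_z$ is then identified with the space of linear forms on $\P^M$ vanishing at $u_1(z)$. Choose linear forms $l_1,\dots,l_r\in\N_z^\vee$ mapping to a basis of $\F_z^\vee$, a nonzero $l_{r+1}\in(\N/\F)^\vee_z$, and a linear form $l_0$ not vanishing at $u_1(z)$. These define a projection
\[ \P^M\times\P^1\dashrightarrow\P^{r+1}\times\P^1, \]
which is smooth near $u(z)$ and maps $C$ onto a curve $C'$.

Let $\K\subset\N^\vee$ be the subbundle of rank $r+1$ that is generically the pullback of the conormal bundle of $C'$. The map $\K\to\F^\vee$ is surjective at $z$. Its kernel is a line bundle $\K_0\subset(\N/\F)^\vee$, whose fiber at $z$ is spanned by $l_{r+1}$. Since $\N/\F$ is nef, $\deg\K_0\leq0$.

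The space of forms of bidegree $(mk,mD)$ on $\P^{r+1}\times\P^1$ has dimension
\begin{equation}\label{eq:dim}
(1+o(1))\,\frac{k^{r+1}D}{(r+1)!}\,m^{r+2}.
\end{equation}
If such a form has order $j$ along $C'$, then its pullback has order $j$ along $C$, and the leading term is a section of $\Sym^j\K\otimes u^*\O(mk,mD)$. The bundle $\Sym^j\K$ has a filtration whose graded pieces embed in $\K_0^{\,i}\otimes\Sym^{j-i}\F^\vee$, for $0\leq i\leq j$. Put $\theta=\Pi/(2^{r+1}\gamma)$. For each $i<\theta m$, apply Lemma~\ref{lem:count} to $\F$ and the line bundle $\K_0^{\,i}\otimes u^*\O(mk,mD)$, whose degree is at most $2kDm$. We find that vanishing to order at least $\theta m$ along $C'$ imposes at most
\[ (1+o(1))\,\theta m\cdot\frac{(2kDm)^{r+1}}{(r+1)!\,D^r\nu_1\cdots\nu_r}\ \leq\ \Big(\frac13+o(1)\Big)\frac{k^{r+1}D}{(r+1)!}\,m^{r+2} \]
conditions, where we used Proposition~\ref{prop:slopes}(c). By \eqref{eq:dim} there is a nonzero form with this order of vanishing when $m\gg0$. Multiplying its divisor by $(r+1)/(\theta m)$ gives an effective $\Q$-divisor of bidegree $(w,wD/k)$ with multiplicity at least $r+1$ along $C'$.

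Since $C'$ has codimension $r+1$, the multiplier ideal $\J$ of this divisor is contained in $\I_{C'}$ \cite[Proposition 9.3.2]{Laz04}. By Nadel vanishing \cite[Theorem 9.4.8]{Laz04},
\[ h^0(\J(a,b))=\chi(\J(a,b))\qquad\text{for } a>w-(r+2),\ \ b>wD/k-2. \]
The right side is a nonzero polynomial of degree at most $r+1$ in $a$ and at most $1$ in $b$. It cannot vanish on the whole grid of integer points with $w-(r+2)<a\leq w$ and $wD/k-2<b\leq wD/k$. So some nonzero small form on $\P^{r+1}\times\P^1$ vanishes on $C'$. Replacing it by a suitable iterated partial derivative, we may assume that it has order exactly one along $C'$.

The differential of its pullback is then a nonzero rational section of $\K$ that kills $\F$. It therefore spans $\K_0$ generically. Finally, let $l_{r+1}$ run through a basis of $(\N/\F)^\vee_z$. The resulting line bundles $\K_0$ are independent at $z$, hence at a general point.
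\end{proof}

Let $V$ be the unique component of $\{G_1=\dots=G_{M-r}=0\}$ containing $C$. At a general point of $C$ it is smooth of dimension $r+1$, and the normal space of $C$ in $V$ is $\F$. A form that does not vanish on $V$ has a finite order $j$ along $C$ in $V$. Its leading term on $V$ is a nonzero \emph{rational} section of $\Sym^j\F^\vee\otimes u^*\O(a,b)$. Poles can occur where $C$ meets the singular locus of $V$, and the next lemma bounds them.

\begin{lemma}\label{lem:poles}
There is an effective divisor $R$ on $\tC$, of degree at most $2MwD$, such that all these leading terms are regular sections of $\Sym^j(\F(-R))^\vee\otimes u^*\O(a,b)$.
\end{lemma}

\begin{proof}
The wedge product $dG_1\wedge\dots\wedge dG_{M-r}$ is a nonzero map from $\det(\N/\F)$ to a line bundle of degree at most $2MwD$. Let $R$ be its divisor of zeros. Then $\deg R\leq2MwD$, since $\deg(\N/\F)\geq0$.

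Fix $z\in\tC$. As $(\N/\F)^\vee$ is a subbundle of $u^*\Omega$, the multiplicity of $R$ at $z$ is the least order at $z$ of a maximal minor of the Jacobian matrix of $G=(G_1,\dots,G_{M-r})$. Label affine coordinates $x_0,\dots,x_r,y_1,\dots,y_{M-r}$ near $u(z)$ so that this least order is attained by $J=\det(\partial G/\partial y)$. By Cramer's rule there are regular vector fields
\[ \xi_i=J\,\frac{\partial}{\partial x_i}+\sum_l a_{il}\,\frac{\partial}{\partial y_l}\qquad(0\leq i\leq r) \]
that kill every $G_l$. In particular they are tangent to $V$ at a general point of $C$.

Let $\mathcal T\subset u^*T_{\P^M\times\P^1}$ be the preimage of $\F$, which is the kernel of $dG$. Let $\zeta$ be a section of $\mathcal T$ near $z$, with $x$-components $\zeta_i$. Then $J\zeta-\sum\zeta_i\xi_i$ has no $x$-components and is killed by $dG$, so it vanishes. Hence the images of the $\xi_i$ generate a subsheaf of $\F$ containing $\F(-R)$ near $z$.

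If a form $P$ has order $j$ along $C$ in $V$, then the value of its leading term on $(\xi_{i_1},\dots,\xi_{i_j})$ is a constant multiple of $u^*(\xi_{i_1}\cdots\xi_{i_j}P)$. This function is regular at $z$, which proves the lemma.
\end{proof}

Write $\deg R=\rho D$, so that $\rho\leq2Mw$. The slopes of $\F(-R)$ are $Dx_1\leq\dots\leq Dx_r$, where $x_i=\nu_{r+1-i}-\rho$. Proposition~\ref{prop:slopes}(b) and (c) give
\[ x_1+\dots+x_i\geq(d_1-\eta)+\dots+(d_i-\eta)\qquad(1\leq i\leq r). \]
The numbers $1/x_i$ are positive and nonincreasing, so summation by parts yields
\[ \sum_i\log\frac{d_i-\eta}{x_i}\leq\sum_i\frac{d_i-\eta-x_i}{x_i}\leq0. \]
Together with \eqref{eq:small}, this shows that
\begin{equation}\label{eq:product}
x_1>\deg Y\qquad\text{and}\qquad x_1\cdots x_r\geq\prod_i(d_i-\eta)\geq\tfrac34\Pi.
\end{equation}

We can now check the assertions of the theorem. The variety $Y$ is cut out set-theoretically by forms of degree $\deg Y$. If one of them did not vanish on $V$, its leading term would be a nonzero section of $\Sym^j(\F(-R))^\vee\otimes u_1^*\O(\deg Y)$ with $j\geq1$. All slopes of this bundle are negative by \eqref{eq:product}. Hence $V\subset Y\times\P^1$.

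Let $v=H^{r+1}\cdot V$, and let $\delta=H^r\cdot h\cdot V$ be the degree of a general fiber. Take a rational number $\epsilon>0$. All sections on $V$ of a large and divisible multiple of $H+\epsilon h$ are restrictions of forms. Filter them by their order along $C$ in $V$. Asymptotic Riemann--Roch, Lemmas~\ref{lem:count} and~\ref{lem:poles}, and \eqref{eq:product} give
\[ v+(r+1)\epsilon\delta=(H+\epsilon h)^{r+1}\cdot V\leq\frac{(D+\epsilon k)^{r+1}}{D^r\cdot\frac34\Pi}. \]
Taking $\epsilon=D/(rk)$, we get $\delta\leq(1+1/r)^rk/(\frac34\Pi)\leq4k/\Pi$, which is (i). Letting $\epsilon\to0$, we get $D\geq\frac34\Pi v$. Since $D>0$, this gives (ii).

For very general $t\in\P^1$, the fiber $C_t$ lies in $X^\circ$, and $\deg V_t<d_1/\gamma$ by \eqref{eq:small}. By Corollary~\ref{cor:isolated}, $C$ is an irreducible component of $V\cap(X\times\P^1)$. By (ii) and Lemma~\ref{lem:bezout}(b), it has multiplicity one. As $V$ is smooth at a general point of $C$, the intersection is transverse there. This is (iii), and Theorem~\ref{thm:curves} is proved.

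\section{Proof of Theorem~\ref{thm:corr}}

Choose $c=c(M)\leq1/100$ such that $4c\leq c_1$, $(8M+1)c\leq1$, and $4c<1/\gamma$ for all $r<M$. Put $\ell=\lfloor d_1/5\rfloor$. Since $d_1\geq1/c$, we have $16c\,d_1\leq\ell$.

We will use the classical fact that a reduced closed subset of $\P^M$ of pure dimension and degree $\delta$ is cut out by forms of degree $\delta$, set-theoretically everywhere and scheme-theoretically at its smooth points. (One takes the cones defined by general linear projections.) The first lemma shows that a fiber of $V$ can be recovered from the corresponding fiber of $C$.

\begin{lemma}\label{lem:recover}
Let $C\subset V$ be as in Theorem~\ref{thm:curves}. For general $t\in\P^1$, every form of degree $\ell$ on $\P^M$ that vanishes on $C_t$ vanishes on $V_t$.
\end{lemma}

\begin{proof}
Monodromy permutes the components of $V_t$ transitively. So each component $Z$ contains at least $k\deg Z/\deg V_t\geq\frac14\Pi\deg Z$ points of $C_t$. These are isolated points of $X\cap Z$ outside $\{\Delta=0\}$. Suppose that a form $P$ of degree $\ell$ vanishes at all of them but not on $Z$. Then Lemma~\ref{lem:bezout}(a), applied to $Z\cap\{P=0\}$, bounds their number by $d_2\cdots d_r\,\ell\deg Z\leq\frac15\Pi\deg Z$. This is a contradiction.
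\end{proof}

Let $X'\subset X\times B$ be a correspondence of degree $k$, and let $\Gamma_b\subset X$ be its fiber over a general point $b\in B$. Define $W_b\subset\P^M$ to be the common zero set of the forms of degree $\ell$ that vanish on $\Gamma_b$. These sets are the general fibers of a reduced closed subset $\W(X')\subset\P^M\times B$, all of whose components dominate $B$.

\begin{lemma}\label{lem:family}
Suppose that $k\leq4c\,d_1\Pi$. Then $\W=\W(X')$ is an irreducible subvariety of $Y\times B$ of dimension $n+r$. For general $b$, the fiber $W_b$ has degree at most $4k/\Pi$, and it is smooth and transverse to $X$ at the points of $\Gamma_b$.

Moreover, let $\iota\colon\P^1\to B$ be a rational curve through a very general point, and let $C_1,\dots,C_s$ be the components of $X'\times_B\P^1$ that dominate $\P^1$. Then the $C_i$ are moving curves, and the components of $\W\times_B\P^1$ that dominate $\P^1$ are the varieties $V_i\supset C_i$ given by Theorem~\ref{thm:curves}.
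\end{lemma}

\begin{proof}
Curves $\iota$ exist because $B$ is uniruled. Over a very general point $b$, the set $\Gamma_b$ lies in $X^\circ$ and $X'\to X$ is \'etale at the points over $b$. So the $C_i$ are moving curves, and their degrees add up to $k\leq c_1d_1\Pi$.

For general $t$, the set $\bigcup_iV_{i,t}$ has degree at most $4k/\Pi\leq\ell$, so it is cut out by forms of degree $\ell$. Together with Lemma~\ref{lem:recover}, this gives
\[ W_{\iota(t)}=\bigcup_iV_{i,t}. \]
In the same way, $C_i\subset V_j$ implies $V_{i,t}\subset V_{j,t}$ and so $V_i=V_j$. Thus $W_{\iota(t)}$ agrees with $V_{i,t}$ near each point of $C_{i,t}$, where it is smooth and transverse to $X$ by Theorem~\ref{thm:curves}(iii). A very general point of our rational curve is a very general point of $B$. This proves everything except irreducibility.

Every component of a general $W_b$ meets $\Gamma_b$. So any component $\W_0$ of $\W$ meets $X'$ in a set dominating $B$, and therefore contains $X'$. The general fiber of $\W_0$ is then a set containing $\Gamma_b$ and cut out by forms of degree $\ell$. It must contain $W_b$, so $\W_0=\W$.
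\end{proof}

From now on $k\leq c\,d_1\Pi$. Put $\W=\W(X')$ and $\delta=\deg W_b$, so that $\delta\leq4k/\Pi<d_1/\gamma$. Any variety of dimension $n+r$ containing $X'$, with fiber degree at most $\ell$, has general fibers cut out by forms of degree $\ell$. It therefore contains $\W$ and equals it. This is the uniqueness statement. Lemma~\ref{lem:bezout}(a) gives $k\leq\delta\Pi$.

\begin{lemma}\label{lem:unique}
The only irreducible component of $p^{-1}(X)\subset\W$ that dominates $X$ is $X'$.
\end{lemma}

\begin{proof}
It is enough to prove this after a birational modification of $B$. So we may assume that every fiber of $\W\to B$ lies in a closed subset of $Y$ of pure dimension $r$ and degree at most $\delta$.

Let $X''$ be a component of $p^{-1}(X)$ dominating $X$. By Corollary~\ref{cor:isolated}, a very general point of $X''$ is isolated in its fiber over $B$. Hence $X''$ has dimension $n$ and dominates $B$. The same corollary shows that it is a correspondence of degree at most $\delta\Pi\leq4c\,d_1\Pi$, so Lemma~\ref{lem:family} applies to it. Since $W_b$ is cut out by forms of degree $\ell$ and contains the fiber of $X''$, we have $\W(X'')\subset\W$. Both are irreducible of the same dimension, so they are equal.

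Suppose that $X''\neq X'$. Pull back to a rational curve through a very general point of $B$, and let $V$ be a component of $\W\times_B\P^1$ dominating $\P^1$. By Lemma~\ref{lem:family}, $V$ satisfies the conclusions of Theorem~\ref{thm:curves} for two distinct curves: a curve $C'$ coming from $X'$, and a curve $C''$ coming from $X''$. Both are components of $V\cap(X\times\P^1)$, and
\[ H\cdot C'+H\cdot C''>\Pi\cdot(H^{r+1}\cdot V). \]
This contradicts Lemma~\ref{lem:bezout}(b).
\end{proof}

Let $(x,b)\in X'$ be general. By generic flatness and Lemma~\ref{lem:family}, the map $\W\to B$ is smooth at $(x,b)$. Both projections of $X'$ are \'etale there. So the tangent space of $\W$ is $T_xW_b\oplus T_{(x,b)}X'$, and it maps isomorphically to $T_xW_b\oplus T_xX=T_xY$. With Lemma~\ref{lem:unique}, this proves (i).

It remains to bound $k$ from below. The set $X\cap W_b$ may have points outside $\Gamma_b$, and even components of positive dimension. We will show that they account for only a small part of the intersection number.

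Choose a smooth affine open set $B_0\subset B$ with \'etale coordinates $b_1,\dots,b_n$. The fact recalled at the start of this section, applied to the generic fiber of $\W\to B$, gives forms $P_1,\dots,P_n$ of degree $\delta$ with coefficients in $\O(B_0)$ that vanish on $\W$ and cut it out in $Y\times B_0$ near a general point. Since $p$ is generically \'etale, the form
\[ g=\det(\partial P_i/\partial b_j), \]
of degree $n\delta$, does not vanish identically on $\W$. Fix a general $b\in B_0$. Then neither $g$ nor $\Delta$ vanishes on any component of $W_b$.

\begin{lemma}\label{lem:arcs}
Let $y(t)$ be a formal arc in $W_b$ with $y(0)\notin\Gamma_b$. Then $\operatorname{ord}_y\I_X\leq2\operatorname{ord}_yg$.
\end{lemma}

\begin{proof}
We use Newton's method to move the arc into $X'$. Put $a=\operatorname{ord}_yg$, and suppose that $a<\infty$ and $\operatorname{ord}_y\I_X\geq2a+1$. Then $y(0)\in X$. Choose formal coordinates $(x,z)$ on $Y$ at $y(0)$ with $X=\{x=0\}$, and write $y(t)=(x(t),z(t))$. Over the ring $A=\C[s][[t]]$, put
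\[ y_s=((1-s)x(t),\,z(t)). \]
Then $y_s\equiv y$ modulo $t^{2a+1}$, and $y_1$ is an arc in $X$. Hence the vector $P(y_s,b)$ is divisible by $t^{2a+1}$, and the matrix $S=(\partial P/\partial b)(y_s,b)$ has determinant $t^a$ times a unit of $A$. In particular $S'=t^aS^{-1}$ has entries in $A$. In formal coordinates at $b$ we have
\[ P(y_s,b+t^av)=P(y_s,b)+t^aSv+t^{2a}Q(v), \]
where $Q$ has order at least two in $v$. The vanishing of this expression is equivalent to
\[ v=-t^{-2a}S'P(y_s,b)-S'Q(v). \]
By successive approximation this has a unique solution $v\in tA^n$, and $v=0$ when $s=0$.

We have obtained an $A$-valued point $(y_s,b+t^av)$ of the scheme $\mathcal Z=\{P_1=\dots=P_n=0\}\subset Y\times B_0$, along which $g$ is $t^a$ times a unit. As $A$ is a domain, this point lies on an irreducible component of $\mathcal Z$. Where $g\neq0$, the scheme $\mathcal Z$ is \'etale over $Y$, and $Y$ is smooth near $y(0)$. So only one component of $\mathcal Z$ passes through the generic point of the arc $s=0$, namely $\W$. Hence our $A$-valued point lies on $\W$.

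Now set $s=1$. We get an arc in $p^{-1}(X)$ at whose generic point $p$ is \'etale. Every component of $p^{-1}(X)$ through such a point dominates $X$. By Lemma~\ref{lem:unique} the arc lies in $X'$. Its center is $(y(0),b)$, so $y(0)\in\Gamma_b$, a contradiction.
\end{proof}

The points of $\Gamma_b$ are smooth points of $W_b$, and they are isolated reduced zeros of $F_1,\dots,F_r$ on $W_b$. So there is a resolution $\widetilde W\to W_b$, an isomorphism near $\Gamma_b$, such that
\[ (F_1,\dots,F_r)\cdot\O_{\widetilde W}=\I_{\Gamma_b}\cdot\O_{\widetilde W}(-Z) \]
for an effective divisor $Z$ disjoint from $\Gamma_b$. Apply Lemma~\ref{lem:arcs} to a general arc transverse to each component of $Z$. Since $\Delta\cdot\I_X\subset(F_1,\dots,F_r)$, we obtain
\[ Z\leq\Sigma,\qquad\text{where }\ \Sigma=\operatorname{div}(g^2\Delta)\sim\tau H,\quad \tau=2n\delta+e\leq d_1. \]

The $F_i$ define sections $\widetilde F_i$ of $\O_{\widetilde W}(d_iH-Z)$ whose common zero scheme is $\Gamma_b$. Put $S_r=\widetilde W$. For $j=r,\dots,1$, let $S_{j-1}\subset S_j$ be the zero scheme of
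\[ \widetilde F_j+\sum_{i<j}A_{ji}\widetilde F_i, \]
where the $A_{ji}$ are general forms of degree $d_j-d_i$. This is a general member of a linear system on $S_j$ whose base locus is the finite set $\Gamma_b$. By descending induction, $S_j$ has pure dimension $j$, and for $j\geq1$ none of its components lies in $\Sigma$. Also $S_0=\Gamma_b$. Since $\Sigma-Z$ is effective and supported in $\Sigma$, and $H$ is nef,
\[ H^{j-1}\cdot S_{j-1}=H^{j-1}\cdot(d_jH-Z)\cdot S_j\geq(d_j-\tau)\,H^j\cdot S_j. \]
Combining these inequalities for $j=r,\dots,1$ gives
\[ k=\deg S_0\geq\delta\prod_{j=1}^r(d_j-2n\delta-e). \]
This is the remaining inequality in (ii), and Theorem~\ref{thm:corr} is proved.

\begin{thebibliography}{99}

\bibitem{BCD14} F.~Bastianelli, R.~Cortini and P.~De Poi, \emph{The gonality theorem of Noether for hypersurfaces}, J. Algebraic Geom. \textbf{23} (2014), 313--339.

\bibitem{BDELU17} F.~Bastianelli, P.~De Poi, L.~Ein, R.~Lazarsfeld and B.~Ullery, \emph{Measures of irrationality for hypersurfaces of large degree}, Compos. Math. \textbf{153} (2017), 2368--2393.

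\bibitem{BM16} F.~Bogomolov and M.~McQuillan, \emph{Rational curves on foliated varieties}, in Foliation Theory in Algebraic Geometry, Springer, 2016, 21--51.

\bibitem{Bos01} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001), 161--221.

\bibitem{Chen21} N.~Chen, \emph{Multiplicative bounds for measures of irrationality on complete intersections}, arXiv preprint, November 2021.

\bibitem{CCZ24} N.~Chen, B.~Church and J.~Zhao, \emph{Curves on complete intersections and measures of irrationality}, with an appendix by M.~Swaminathan, arXiv:2406.12101.

\bibitem{EV83} H.~Esnault and E.~Viehweg, \emph{Sur une minoration du degr\'e d'hypersurfaces s'annulant en certains points}, Math. Ann. \textbf{263} (1983), 75--86.

\bibitem{GR91} S.~Greco and G.~Raciti, \emph{The L\"uroth semigroup of plane algebraic curves}, Pacific J. Math. \textbf{151} (1991), 43--56.

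\bibitem{Har68} R.~Hartshorne, \emph{Cohomological dimension of algebraic varieties}, Ann. of Math. (2) \textbf{88} (1968), 403--450.

\bibitem{HLU20} J.~Hotchkiss, C.~C.~Lau and B.~Ullery, \emph{The gonality of complete intersection curves}, J. Algebra \textbf{560} (2020), 579--608.

\bibitem{Laz97} R.~Lazarsfeld, \emph{Lectures on linear series}, in Complex Algebraic Geometry, IAS/Park City Math. Ser. 3, Amer. Math. Soc., 1997, 161--219.

\bibitem{Laz04} R.~Lazarsfeld, \emph{Positivity in Algebraic Geometry I, II}, Springer, 2004.

\bibitem{LSU23} J.~Levinson, D.~Stapleton and B.~Ullery, \emph{Minimal degree fibrations in curves and the asymptotic degree of irrationality of divisors}, arXiv:2304.09963.

\bibitem{NR98} T.~Napier and M.~Ramachandran, \emph{The $L^2$ $\bar\partial$-method, weak Lefschetz theorems, and the topology of K\"ahler manifolds}, J. Amer. Math. Soc. \textbf{11} (1998), 375--396.

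\bibitem{Pao95} R.~Paoletti, \emph{Free pencils on divisors}, Math. Ann. \textbf{303} (1995), 109--123.

\bibitem{Ser87} F.~Serrano, \emph{Extension of morphisms defined on a divisor}, Math. Ann. \textbf{277} (1987), 395--413.

\bibitem{Som76} A.~J.~Sommese, \emph{On manifolds that cannot be ample divisors}, Math. Ann. \textbf{221} (1976), 55--72.

\bibitem{SU20} D.~Stapleton and B.~Ullery, \emph{The degree of irrationality of hypersurfaces in various Fano varieties}, Manuscripta Math. \textbf{161} (2020), 377--408.

\end{thebibliography}

\end{document}
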